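\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\supp}{supp}
\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\N}{\mathbb N}
\newcommand*{\Bound}{\mathbb B}
\newcommand*{\Cst}{\mathrm C^*}
\newcommand*{\Cred}{\mathrm{C^*_r}}
\newcommand*{\red}{\mathrm r}
\newcommand*{\Cont}{\mathrm C}
\newcommand*{\Contc}{\mathrm{C_c}}
\newcommand*{\Bor}{\mathfrak B}
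\newcommand*{\GL}{\mathrm{GL}}
\newcommand*{\Hol}{\mathrm{Hol}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\newcommand*{\norm}[1]{\lVert#1\rVert}
\newcommand*{\abs}[1]{\lvert#1\rvert}
\newcommand*{\braket}[2]{\langle#1{\mid}#2\rangle}
\newcommand*{\dd}{\,\mathrm d}
\newcommand*{\into}{\rightarrowtail}
\newcommand*{\onto}{\twoheadrightarrow}

\begin{document}
\title[Inner exactness and weak containment for smooth groupoids]{Inner exactness and weak containment\\for smooth étale groupoids and foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Hausdorff étale groupoid of class \(C^2\) is inner exact, and that it is amenable once its full and reduced C*-algebras agree. The same holds for Hausdorff holonomy groupoids of \(C^2\)-foliations and for \(C^1\)-actions of arbitrary countable groups on manifolds. No exactness is assumed. The results follow from a version of Lusin's Theorem that controls the reduced norm, which we prove by moving regular representations along random paths.
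\end{abstract}
\maketitle

\section{Introduction}
\label{sec:introduction}

Let \(G\) be a locally compact groupoid with a Haar system. An invariant open set \(U\) of units, with complement \(Z\), gives an ideal and a quotient of its reduced \(\Cst\)-algebra,
\begin{equation}
\label{eq:sequence}
\Cred(G|_U)\into \Cred(G)\onto \Cred(G|_Z).
\end{equation}
The groupoid is \emph{inner exact} if this sequence is exact for every \(U\). It has the \emph{weak containment property} if the quotient map \(\Cst(G)\to\Cred(G)\) is injective. Amenable groupoids have both properties. A group is trivially inner exact, and Hulanicki's Theorem says that it is amenable if it has the weak containment property.

Both statements about groups fail for groupoids; see~\cite{AD} for a survey. Higson, Lafforgue and Skandalis~\cite{HLS} use the failure of inner exactness to disprove the Baum--Connes conjecture for groupoids and for foliations. Buss, Exel and Meyer~\cite{BEM} show that inner exactness is precisely what makes the decomposition
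\begin{equation}
\label{eq:iterated}
\Cred(G)\rtimes_\red S\cong\Cred(G\rtimes S)
\end{equation}
hold for all actions of inverse semigroups \(S\) on \(G\). And Willett~\cite{Willett} constructs a non-amenable étale groupoid with the weak containment property.

The foliations in~\cite{HLS} have non-Hausdorff holonomy groupoids. The Hausdorff group bundles in~\cite{HLS,Willett} have totally disconnected unit spaces. This leaves out the most classical groupoids. What happens for a foliation with Hausdorff holonomy groupoid, say, a real analytic one? What happens for a group of diffeomorphisms?

The general criteria in the literature assume exactness in some form. Actions of exact groups are inner exact by definition. Weak containment implies amenability for actions of exact groups on spaces, by work of Matsumura~\cite{Matsumura} and of Buss, Echterhoff and Willett~\cite{BEW:amenability}. Kranz~\cite{Kranz} extends this to étale groupoids that are strongly amenable at infinity. (The corresponding problem for Roe algebras is treated in~\cite{FLZ}.) We know no way to verify these hypotheses for a general holonomy groupoid or a general group of diffeomorphisms.

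We show that they are not needed. Let \(G\) be a Hausdorff étale groupoid of class \(C^2\), or the holonomy groupoid of a \(C^2\)-foliation, assumed Hausdorff, or the transformation groupoid of a \(C^1\)-action of any countable group on a manifold. We prove that \(G\) is inner exact and that
\[
\Cst(G)=\Cred(G)\quad\iff\quad G\text{ is amenable}
\]
(see Theorems \ref{the:inner_exact}, \ref{the:amenable} and~\ref{the:foliations}). Amenability is also equivalent to the weak expectation property for \(\Cred(G)\). It follows that~\eqref{eq:iterated} always holds for these groupoids. It also follows that the ideals in the reduced \(\Cst\)-algebra of any \(C^2\)-foliation without holonomy correspond to its open saturated subsets. The study of these ideals goes back to Fack and Skandalis~\cite{FS}, and the amenable case is contained in~\cite{Renault}.

These results have a common source. We prove that a bounded Borel function with compact support on a smooth Hausdorff étale groupoid agrees, over a set of units of almost full measure, with a continuous function of almost the same reduced norm (Theorem~\ref{the:Lusin}). We call this the \emph{Lusin property}. It implies that the normal extension of a representation of \(\Cred(G)\) to Borel functions is still bounded by the reduced norm. Exactness enters the work of Matsumura through a bound of this kind.

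To prove the Lusin property, we compare the regular representation at a unit with the regular representations at units where the Borel function is under control. We move the relevant part of the orbit there along short random paths. Since \(G\) is Hausdorff, arrows that are continued along a path neither merge nor split. The difficulty is that the paths at neighbouring points of the orbit must correspond to each other exactly, with high probability. That is, their distributions must be almost equivariant in total variation. We deal with the derivative of the holonomy through the Iwasawa decomposition of \(\GL_d(\R)\). We deal with its non-linear part by a midpoint construction of random paths that carry random frames. This step works for groupoids of class \(C^{1,\alpha}\) with \(\alpha>1/2\), and it is unnecessary for group actions.

Our theorems become false if \(G\) is not Hausdorff (Example~\ref{exa:non-Hausdorff}). They do not say that \(\Cred(G)\) is an exact \(\Cst\)-algebra: a non-exact group may act trivially on a manifold. We leave open whether Hausdorff holonomy groupoids are always exact.

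\section{Borel functions and the Lusin property}
\label{sec:Lusin}

Until Section~\ref{sec:foliations}, \(G\) is a second countable, locally compact, Hausdorff, étale groupoid with unit space \(X\) and range and source maps \(r,s\). We write \(G_x\defeq s^{-1}(x)\) for \(x\in X\) and \(G|_Y\defeq r^{-1}(Y)\cap s^{-1}(Y)\) for \(Y\subseteq X\). An open bisection \(B\) defines a homeomorphism \(\theta_B\colon s(B)\to r(B)\). A measure on \(X\) is \emph{quasi-invariant} if all the maps \(\theta_B\) preserve its null sets. Measures are Borel measures, and the norm of a signed measure is its total variation.

Let \(\Bor(G)\) be the convolution \(^*\)-algebra of bounded Borel functions on \(G\) that vanish outside a compact set. For \(a\in\Bor(G)\) and \(x\in X\), let \(\lambda_x(a)\) be the operator on \(\ell^2(G_x)\) with matrix \((a(\gamma'\gamma^{-1}))_{\gamma',\gamma\in G_x}\). Its norm depends only on the orbit of \(x\). Put
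\[
\norm a_\red\defeq\sup_{x\in X}\norm{\lambda_x(a)}.
\]
Thus \(\Cred(G)\) is the completion of \(\Contc(G)\) in this norm. For bounded Borel functions \(f,h\) on \(X\), let \((fah)(g)\defeq f(r(g))a(g)h(s(g))\). Then \(\norm{fah}_\red\le\norm f_\infty\norm a_\red\norm h_\infty\).

\begin{definition}
\label{def:Lusin}
The groupoid \(G\) has the \emph{Lusin property} if, for every \(a\in\Bor(G)\), every finite measure \(\mu\) on \(X\) and every \(\eps>0\), there are a compact set \(K\subseteq X\) and \(b\in\Contc(G)\) with
\[
\mu(X\setminus K)<\eps,\qquad 1_Kb1_K=1_Ka1_K,\qquad \norm b_\red\le\norm a_\red+\eps.
\]
\end{definition}

The classical theorem of Lusin gives the first two conditions. It says nothing about \(\norm{\lambda_x(b)}\) when the orbit of \(x\) stays close to \(K\) without meeting it.

\begin{lemma}
\label{lem:restrict}
If \(G\) has the Lusin property and \(Y\subseteq X\) is locally closed and invariant, then \(G|_Y\) has the Lusin property.
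\end{lemma}

\begin{proof}
Extend \(a\in\Bor(G|_Y)\) and the measure \(\mu\) on \(Y\) by zero. This does not change \(\norm a_\red\). Choose \(K\) and \(b\) for these data. Since \(\mu\) is inner regular, we may shrink \(K\) so that \(K\subseteq Y\). Let \(h\in\Contc(Y)\) satisfy \(1_K\le h\le1\). Restrict \(b\) to \(G|_Y\) and multiply it by \(h\) on both sides.
\end{proof}

Let \(\pi\) be a nondegenerate representation of \(\Cst(G)\). If \(a\in\Contc(G)\) is supported in an open bisection, then \(\norm{\pi(a)}\le\norm a_\infty\). So each matrix coefficient of \(\pi\) is a complex Radon measure on \(G\). Integration against these measures extends \(\pi\) to a \(^*\)-representation \(\bar\pi\) of \(\Bor(G)\). We also write \(\bar\pi\) for the Borel functional calculus of \(\pi|_{\Cont_0(X)}\). Then \(\bar\pi(fah)=\bar\pi(f)\bar\pi(a)\bar\pi(h)\). The multiplicativity statements follow from the continuous case by dominated convergence, one variable at a time.

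\begin{proposition}
\label{pro:tempered}
Let \(G\) have the Lusin property and let \(\pi\) be a nondegenerate representation of \(\Cred(G)\). Let \(Y\subseteq X\) be an invariant Borel set with \(\bar\pi(1_Y)=1\). Then
\[
\norm{\bar\pi(a)}\le\sup_{x\in Y}\norm{\lambda_x(a)}\qquad\text{for all }a\in\Bor(G).
\]
\end{proposition}

\begin{proof}
We have \(\bar\pi(a)=\bar\pi(a1_Y)\), and the right hand side is \(\norm{a1_Y}_\red\). So we may assume \(Y=X\). Let \(\xi,\eta\) be unit vectors and let \(\mu\) be the sum of their spectral measures on \(X\). Choose \(K\) and \(b\) as in Definition~\ref{def:Lusin}, and put \(p\defeq\bar\pi(1_K)\). Then
\[
\abs{\braket{p\xi}{\bar\pi(a)p\eta}}=\abs{\braket{p\xi}{\pi(b)p\eta}}\le\norm b_\red\le\norm a_\red+\eps.
\]
Since \(\norm{\xi-p\xi}^2+\norm{\eta-p\eta}^2<\eps\), the claim follows as \(\eps\to0\).
\end{proof}

\begin{remark}
Write \(\Cred(G)=A\rtimes_\red S\) with \(A=\Cont_0(X)\) and the inverse semigroup \(S\) of open bisections. Then \(\Bor(G)\) is a subalgebra of the algebra \(A''\rtimes_{\mathrm{alg}}S\) of~\cite{BEM}. By Proposition~\ref{pro:tempered}, its canonical map to \((A\rtimes_\red S)''\) is contractive for the reduced norm. For a group, such a bound on the whole bidual, for all coefficient algebras, characterises exactness~\cite{BEW:minimal}. The idea comes from property~C of Archbold and Batty and from~\cite{Matsumura}.
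\end{remark}

\section{Transport along paths}
\label{sec:transport}

We say that \(G\) is \emph{of class \(C^k\)} if \(X\) is a manifold without boundary, of some dimension \(d\), and all the maps \(\theta_B\) are of class \(C^k\). It is \emph{of class \(C^{1,\alpha}\)} if their first derivatives are locally Hölder continuous of exponent \(\alpha\). Class \(C^2\) implies class \(C^{1,1}\).

\begin{definition}
\label{def:smooth}
We call \(G\) \emph{sufficiently smooth} if one of the following holds:
\begin{enumerate}[label=\textup{(S\arabic*)}]
\item\label{S1} \(G\) is of class \(C^{1,\alpha}\) for some \(\alpha\in(1/2,1]\);
\item\label{S2} \(G\) is of class \(C^1\), and there is a continuous homomorphism \(\ell\) from \(G\) to a discrete group with \(\ell^{-1}(1)=X\).
\end{enumerate}
\end{definition}

Condition~\ref{S2} covers actions, and partial actions, of countable groups by \(C^1\)-diffeomorphisms. Both conditions pass to \(G|_{X_0}\) for any open subset \(X_0\subseteq X\).

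We fix one of the two cases and treat both with the same words. In case~\ref{S1}, a \emph{path} in \(G\) is a continuous map \([0,1]\to G\), and a \emph{slice} is an open bisection. In case~\ref{S2}, a \emph{path} is a map \(g\colon\{0,1\}\to G\) with \(\ell(g(0))=\ell(g(1))\), and a \emph{slice} is an open bisection on which \(\ell\) is constant. In either case, paths may be inverted and multiplied pointwise. A \emph{lift} of a path \(c\) in \(X\) is a path \(g\) with \(s\circ g=c\). If \(B\) is a slice, then any path in \(s(B)\) has a lift in \(B\). Spaces of paths carry the compact-open topology.

\begin{lemma}
\label{lem:lifts}
Two lifts of the same path that agree at one time are equal. For \(g_0\in G\), the paths in \(X\) with a lift starting at \(g_0\) are open among the paths starting at \(s(g_0)\), and the lift depends continuously on the path.
\end{lemma}

\begin{proof}
In case~\ref{S2}, this holds because the fibres of \(\ell\) are open bisections. In case~\ref{S1}, the set of times where two lifts agree is open because \(s\) is a local homeomorphism, and closed because \(G\) is Hausdorff. Given a lift \(g\) of \(c\), choose \(0=t_0<\dots<t_n=1\) and slices \(B_i\supseteq g([t_{i-1},t_i])\). Any path close to \(c\) maps \([t_{i-1},t_i]\) into \(s(B_i)\), and it maps \(t_i\) into \(s(B_i\cap B_{i+1})\) for \(0<i<n\). Its lifts to the slices \(B_i\) then fit together.
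\end{proof}

Fix \(x\in X\) and distinct arrows \(\gamma_1,\dots,\gamma_n\in G_x\). We are going to move their ranges along paths. Let \(\Omega_i\) be the space of paths in \(X\) that start at \(r(\gamma_i)\). Call \(c\in\Omega_i\) and \(c'\in\Omega_k\) \emph{equivalent} if there is a path \(g\) in \(G\) with
\begin{equation}
\label{eq:equivalent}
g(0)=\gamma_k\gamma_i^{-1},\qquad s\circ g=c,\qquad r\circ g=c'.
\end{equation}
This is an equivalence relation on the disjoint union \(\bigsqcup_i\Omega_i\). By Lemma~\ref{lem:lifts}, it is the identity on each \(\Omega_i\), and it identifies an open subset of \(\Omega_i\) homeomorphically with an open subset of \(\Omega_k\). So the quotient \(\Omega\) is a standard Borel space: we may identify it with the Borel set of those paths that have the least index in their class. The canonical maps \(\iota_i\colon\Omega_i\to\Omega\) are Borel isomorphisms onto Borel subsets. If \(\omega=\iota_i(c)=\iota_k(c')\), we put \(g_{ki}(\omega)\defeq g(1)\) for the unique path \(g\) in~\eqref{eq:equivalent}.

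Now let \(\Pi_i\) be any probability measures on \(\Omega_i\). Let \(P\defeq\sum_i(\iota_i)_*\Pi_i\), and let \(p_i\) be a density of \((\iota_i)_*\Pi_i\) with respect to \(P\) that vanishes outside \(\iota_i(\Omega_i)\). For \(a\in\Bor(G)\), define an \(n\times n\)-matrix \(\Phi(a)\) by
\begin{equation}
\label{eq:Phi}
\Phi(a)_{ki}\defeq\int_{\iota_k(\Omega_k)\cap\iota_i(\Omega_i)}a(g_{ki}(\omega))\sqrt{p_k(\omega)p_i(\omega)}\dd P(\omega).
\end{equation}

\begin{proposition}
\label{pro:transport}
We have \(\norm{\Phi(a)}\le\norm a_\red\).
\end{proposition}

\begin{proof}
For \(\omega\in\Omega\), let \(I\) be the set of \(i\) with \(\omega\in\iota_i(\Omega_i)\). The uniqueness of lifts gives \(g_{lk}(\omega)g_{ki}(\omega)=g_{li}(\omega)\) for \(i,k,l\in I\). If \(g_{ki}(\omega)\) is a unit, then the lifts \(g\) and \(c\) of \(c\) in~\eqref{eq:equivalent} agree at time \(1\). Then they agree at time \(0\), and so \(k=i\). Hence, for fixed \(i_0\in I\), the arrows \(h_k\defeq g_{ki_0}(\omega)\) for \(k\in I\) are distinct, have the same source, and satisfy \(g_{ki}(\omega)=h_kh_i^{-1}\). Thus \((a(g_{ki}(\omega)))_{k,i\in I}\) is a compression of \(\lambda_z(a)\) for some \(z\in X\). For \(\xi,\eta\in\C^n\), this and the Cauchy--Schwarz inequality give
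\[
\abs{\braket\xi{\Phi(a)\eta}}
\le\norm a_\red\int_\Omega\Bigl(\sum_k\abs{\xi_k}^2p_k\Bigr)^{1/2}\Bigl(\sum_i\abs{\eta_i}^2p_i\Bigr)^{1/2}\dd P
\le\norm a_\red\norm\xi\norm\eta.\qedhere
\]
\end{proof}

\section{Almost equivariant random paths}
\label{sec:random}

Proposition~\ref{pro:transport} is useful if \(p_k\) is close to \(p_i\) whenever \(\gamma_k\gamma_i^{-1}\) is near the support of \(a\). We shall achieve this by three random choices: first a frame, then an end point, and then a path to that end point. This section takes place in \(\R^d\) with \(d\ge1\). A \emph{frame} is an element of \(\GL_d\defeq\GL_d(\R)\), and \(B(y,\rho)\) denotes an open Euclidean ball.

\subsection{Frames}

The first lemma is a form of the well known amenability of the action of \(\GL_d\) on its flag manifold.

\begin{lemma}
\label{lem:frames}
Let \(H\subseteq\GL_d\) be compact and \(\delta>0\). There are a compact set \(Q\subseteq\GL_d\) and probability measures \(m_A\) on \(Q\) for \(A\in\GL_d\), such that \(\norm{h_*m_A-m_{hA}}<\delta\) for all \(h\in H\) and \(A\in\GL_d\).
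\end{lemma}

\begin{proof}
Let \(\Sigma\) be the group of upper triangular matrices with positive diagonal entries. For \(A\in\GL_d\), there is a unique \(k(A)\in\mathrm O(d)\) with \(A\in k(A)\Sigma\). The group \(\Sigma\) is solvable, hence amenable. By Reiter's condition, it carries a compactly supported probability measure \(m\) with \(\norm{\sigma_*m-m}<\delta\) for all \(\sigma\) in the compact set \(\Sigma\cap\mathrm O(d)H\mathrm O(d)\). Put \(m_A\defeq k(A)_*m\) and \(Q\defeq\mathrm O(d)\supp m\). Then \(\norm{h_*m_A-m_{hA}}=\norm{\sigma_*m-m}\) for \(\sigma\defeq k(hA)^{-1}hk(A)\), which lies in that compact set.
\end{proof}

\subsection{End points}

Let \(\mu\) be a finite measure on \(\R^d\) and let \(\phi(v)\defeq\max\{0,1-\abs v\}\). For a point \(y\), a frame \(u\) and \(\rho>0\), let \(\mu^\rho_{y,u}\) be the probability measure proportional to
\[
\phi\bigl(u^{-1}(z-y)/\rho\bigr)\dd\mu(z),
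\]
provided this measure is non-zero. For fixed \(\rho\), it is defined on an open set of pairs \((y,u)\) containing \(\supp\mu\times\GL_d\), and it is a norm-continuous function of \((y,u)\). It is concentrated on \(B(y,\norm u\rho)\).

\begin{lemma}
\label{lem:endpoints}
Let \(Q\subseteq\GL_d\) be compact. The following functions of \(y\) tend to \(0\) in \(\mu\)-measure as \(\rho\to0\):
\begin{enumerate}
\item the function \(\sup_{u\in Q}\int\abs{f(z)-f(y)}\dd\mu^\rho_{y,u}(z)\), for any \(f\in L^1(\mu)\);
\item the function \(\sup_{u\in Q}\norm{\theta_*\mu^\rho_{y,u}-\mu^\rho_{\theta(y),D\theta(y)u}}\) on a compact set \(L\subseteq U\), for any \(C^1\)-diffeomorphism \(\theta\colon U\to U'\) between open sets such that \(\theta_*(\mu|_U)\) is equivalent to \(\mu|_{U'}\).
\end{enumerate}
\end{lemma}

\begin{proof}
Fix \(T\ge1\). For \(y\in\supp\mu\) and \(f\in L^1(\mu)\), put
\[
M_\rho f(y)\defeq\frac1{\mu(B(y,\rho/T))}\int_{B(y,T\rho)}\abs f\dd\mu,\qquad
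O_\rho f(y)\defeq M_\rho\bigl(f-f(y)\bigr)(y).
\]
Any ball \(B(z,T\rho)\) is covered by \(N_0\) Borel sets of diameter less than \(\rho/T\), where \(N_0\) depends only on \(T\) and \(d\). The \(\mu\)-integral of \(y\mapsto 1/\mu(B(y,\rho/T))\) over such a set is at most \(1\). So Fubini's Theorem gives \(\norm{M_\rho f}_1\le N_0\norm f_1\). In particular, \(M_\rho1\) is bounded in \(L^1(\mu)\). Write \(f=f_1+f_2\) with \(f_1\in\Contc(\R^d)\) and \(\norm{f_2}_1\) arbitrarily small. If \(\varpi\) is the modulus of continuity of \(f_1\), then
\[
O_\rho f\le\bigl(\varpi(T\rho)+\abs{f_2}\bigr)M_\rho1+M_\rho f_2.
\]
Markov's inequality now shows that \(O_\rho f\to0\) in measure.

For \(T\) large and \(u\in Q\), the function \(\phi_1(z)\defeq\phi(u^{-1}(z-y)/\rho)\) is at least \(1/2\) on \(B(y,\rho/T)\) and vanishes outside \(B(y,T\rho)\). So the function in~(1) is at most \(2O_\rho f\).

For~(2), write \((\theta^{-1})_*(\mu|_{U'})=J\mu\), where \(J\in L^1(\mu)\) and \(J>0\) on \(U\). Let \(y\in L\cap\supp\mu\), so that \(\theta(y)\in\supp\mu\), and let \(u\in Q\). All estimates below are uniform in \(y\) and \(u\). For small \(\rho\), the measure \(\mu^\rho_{\theta(y),D\theta(y)u}\) is concentrated on \(U'\), and its image under \(\theta^{-1}\) is proportional to \(\phi_2J\mu\), where
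\[
\phi_2(z)\defeq\phi\bigl(u^{-1}D\theta(y)^{-1}(\theta(z)-\theta(y))/\rho\bigr).
\]
Since \(\theta^{-1}\) is Lipschitz near \(\theta(L)\), we may take \(T\) so large that \(\phi_2\) also vanishes outside \(B(y,T\rho)\). Since \(\theta\) is of class \(C^1\) and \(\phi\) is Lipschitz, \(\abs{\phi_1-\phi_2}\le\tau(\rho)\) for a function \(\tau\) with \(\tau(\rho)\to0\). Non-zero vectors in a normed space satisfy \(\bigl\lVert p/\norm p-q/\norm q\bigr\rVert\le2\norm{p-q}/\norm p\). We apply this to \(p=J(y)\phi_1\) and \(q=J\phi_2\) in \(L^1(\mu)\). It bounds the function in~(2) by
\[
4\,O_\rho J(y)/J(y)+4\tau(\rho)M_\rho1(y),
\]
which tends to \(0\) in measure.
\end{proof}

\subsection{Paths with given end points}

A diffeomorphism does not preserve straight lines. It does not preserve the measure class of Brownian motion either, because it changes the covariance. We therefore use Lévy's midpoint construction with a covariance that is itself random. The comparison of the two distributions follows Kakutani's method for product measures~\cite{Kakutani}. Measures on function spaces that are quasi-invariant under smoother diffeomorphisms go back to Shavgulidze~\cite{Shavgulidze}.

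\begin{proposition}
\label{pro:bridges}
Let \(\alpha\in(1/2,1]\). For \(y,z\in\R^d\), \(u\in\GL_d\) and \(\rho>0\), there are probability measures \(W^\rho_{y,z,u}\) on the continuous paths from \(y\) to \(z\), depending measurably on \((y,z,u)\), with the following properties. Let \(R\ge1\), and assume \(\norm u,\norm{u^{-1}}\le R\) and \(\abs{z-y}\le R\rho\).
\begin{enumerate}
\item Almost every path stays within distance \(T\rho\) of \(y\), where \(T\ge R\) depends only on \(R\) and \(\alpha\).
\item Let \(\theta\colon U\to U'\) be a \(C^{1,\alpha}\)-diffeomorphism between open sets and let \(L\subseteq U\) be compact. There are \(C,\rho_0>0\), depending only on \(\theta,L,R,\alpha\), such that, for \(y\in L\) and \(\rho<\rho_0\),
\[
\bigl\lVert\theta_*W^\rho_{y,z,u}-W^\rho_{\theta(y),\theta(z),D\theta(y)u}\bigr\rVert\le C\rho^\alpha.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
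Since \(\alpha>1/2\), there is \(\beta\in(1/2,1)\) with \(2\beta^{2\alpha}<1\). Put \(\eps_k\defeq1/(2k^2)\) and
\[
\mathcal O\defeq\{(v,w)\in\R^d\times\mathbb M_d(\R)\mid\abs v<1,\ \norm w<1\}.
\]
Fix a smooth function \(\chi\ge0\) with compact support in \(\mathcal O\) and \(\int\chi^2=1\). Let \(I_k\defeq 2^{-k}\mathbb Z\cap[0,1]\). For the dyadic numbers \(t\in(0,1)\), let \((v_t,w_t)\) be independent random variables with density \(\chi^2\). Put \(c(0)\defeq y\), \(c(1)\defeq z\) and \(u(0)\defeq u\). For \(k\ge1\) and \(t\in I_k\setminus I_{k-1}\), let \(t_\pm\defeq t\pm2^{-k}\) and define recursively
\begin{equation}
\label{eq:recursion}
c(t)\defeq\frac{c(t_-)+c(t_+)}2+\rho\beta^ku(t_-)v_t,\qquad
u(t)\defeq u(t_-)(1+\eps_kw_t).
\end{equation}
Each \(u(t)\) is the product of \(u\) and at most one factor from each level \(k\). Hence \(\norm{u(t)^{\pm1}}\le R'\defeq R\prod_k(1-\eps_k)^{-1}<\infty\). The piecewise linear interpolations of \(c|_{I_{k-1}}\) and \(c|_{I_k}\) differ by at most \(R'\rho\beta^k\). So \(c\) extends to a continuous path. Let \(W^\rho_{y,z,u}\) be its distribution. Then~(1) holds with \(T\defeq R'/(1-\beta)\).

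We prove~(2). Let \(\rho\) be so small that the closed \(T\rho\)-neighbourhood of \(L\) lies in a fixed compact subset of \(U\). The letter \(C\) denotes constants as in the statement. The largest distance \(\Delta_k\) between the values of \(c\) at consecutive points of \(I_k\) satisfies \(\Delta_0\le R\rho\) and \(\Delta_k\le\Delta_{k-1}/2+R'\rho\beta^k\). Since \(\beta>1/2\), this gives
\begin{equation}
\label{eq:increments}
\Delta_k\le C\rho\beta^k.
\end{equation}

Put \(\tilde c(t)\defeq\theta(c(t))\) and \(\tilde u(t)\defeq D\theta(c(t))u(t)\). These satisfy the recursion~\eqref{eq:recursion} with the initial data \((\theta(y),\theta(z),D\theta(y)u)\) and with new variables \((\tilde v_t,\tilde w_t)=\Psi_t(v_t,w_t)\). Here \(\Psi_t\) depends only on \(c(t_\pm)\) and \(u(t_-)\). To write it down, let
\[
p(v)\defeq\frac{c(t_-)+c(t_+)}2+\rho\beta^ku(t_-)v,\qquad
E(v)\defeq\tilde u(t_-)^{-1}D\theta(p(v))u(t_-).
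\]
Then \(\Psi_t(v,w)=(\tilde v,\tilde w)\), where
\[
\tilde v=\frac{\tilde u(t_-)^{-1}}{\rho\beta^k}\Bigl(\theta(p(v))-\frac{\tilde c(t_-)+\tilde c(t_+)}2\Bigr),\qquad
\tilde w=\frac{E(v)-1}{\eps_k}+E(v)w.
\]
The map \(v\mapsto\tilde v\) is a \(C^1\)-diffeomorphism onto its image with derivative \(E(v)\), and \(\tilde w\) is an invertible affine function of \(w\). So \(\Psi_t\) is injective on \(\mathcal O\). By Fubini's Theorem, it obeys the change of variables formula with the Jacobian \(\mathcal J\defeq\abs{\det E}^{d+1}\).

Let \(\sigma_k\defeq(\rho\beta^k)^\alpha\). By~\eqref{eq:increments}, the points \(c(t_+)\) and \(p(v)\) for \(\abs v<1\) are within distance \(C\rho\beta^k\) of \(c(t_-)\). The Hölder continuity of \(D\theta\) gives \(\norm{E(v)-1}\le C\sigma_k\). The first order Taylor expansion of \(\theta\) at \(c(t_-)\) gives \(\abs{\tilde v-v}\le C\sigma_k\). Thus
\begin{equation}
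\label{eq:small}
\abs{\Psi_t-\mathrm{id}}\le Ck^2\sigma_k,\qquad\abs{\mathcal J-1}\le C\sigma_k\qquad\text{on }\mathcal O.
\end{equation}
For small \(\rho\), these bounds are small uniformly in \(k\). Then \(\supp\chi\subseteq\Psi_t(\mathcal O)\): for \(q_0\in\supp\chi\), apply Brouwer's Fixed Point Theorem to \(q\mapsto q_0+q-\Psi_t(q)\) on a small closed ball around \(q_0\). The image under \(\Psi_t\) of the density \(\chi^2\) is \(\psi_t^2\), where \(\psi_t\circ\Psi_t=\chi/\sqrt{\mathcal J}\) and \(\psi_t=0\) outside \(\Psi_t(\mathcal O)\). By~\eqref{eq:small},
\begin{equation}
\label{eq:affinity}
2-2\int\psi_t\chi=\norm{\psi_t-\chi}_2^2=\int_{\mathcal O}\bigl\lvert\chi-(\chi\circ\Psi_t)\sqrt{\mathcal J}\bigr\rvert^2\le Ck^4\sigma_k^2.
\end{equation}

The new variables of the levels below \(k\) determine \(\tilde c\) and \(\tilde u\) at those levels, hence also \(c\) and \(u\), and hence the maps \(\Psi_t\) at level \(k\). Given them, the \(2^{k-1}\) new variables of level \(k\) are independent with densities \(\psi_t^2\). So the joint density of the new variables of the first \(n\) levels is \(\tilde F^2\) with \(\tilde F=\prod_t\psi_t\). The joint density of the old variables is \(F^2\) with \(F=\prod_t\chi\). We integrate one level at a time, beginning with the last one. Since~\eqref{eq:affinity} is uniform in the earlier variables, this gives
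\[
\int\tilde FF\ge\prod_{k=1}^n(1-Ck^4\sigma_k^2)^{2^{k-1}}
\ge1-C\rho^{2\alpha}\sum_{k=1}^\infty k^4(2\beta^{2\alpha})^k.
\]
The series converges. Thus \(\norm{\tilde F^2-F^2}_1\le2\norm{\tilde F-F}_2\le C\rho^\alpha\), independently of \(n\). The same bound then holds for the distributions of the two infinite families of variables. The recursion with the initial data \((\theta(y),\theta(z),D\theta(y)u)\) maps these distributions to the two measures in~(2).
\end{proof}

In case~\ref{S2}, we instead let \(W^\rho_{y,z,u}\) be the point mass at the path \(0\mapsto y\), \(1\mapsto z\). Then Proposition~\ref{pro:bridges} holds trivially, with \(T=R\) and with no error in~(2), for any homeomorphism \(\theta\).

\section{The Lusin property for smooth groupoids}
\label{sec:main}

\begin{theorem}
\label{the:Lusin}
Let \(G\) be a second countable, Hausdorff, étale groupoid that is sufficiently smooth. Then \(G\) has the Lusin property. So has \(G|_Y\) for any locally closed, invariant subset \(Y\subseteq X\).
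\end{theorem}

\begin{proof}
By Lemma~\ref{lem:restrict}, it suffices to treat \(G\). If \(d=0\), then \(G\) is discrete and \(\Bor(G)=\Contc(G)\). So assume \(d\ge1\), and let \(a,\mu,\eps\) be given.

First we make two reductions. Cover \(G\) by open bisections \(B'_n\) for \(n\in\N\). We may replace \(\mu\) by the larger measure \(\mu+\sum_n2^{-n}(\theta_{B'_n})_*(\mu|_{s(B'_n)})\), which is quasi-invariant. Next, cover \(X\) by coordinate balls \(O_n\) with \(\mu(\partial O_n)=0\). The disjoint union \(X_0\) of the open sets \(O_n\setminus\bigcup_{k<n}\overline{O_k}\) has full measure and is diffeomorphic to an open subset of \(\R^d\). Choose a compact set \(K_0\subseteq X_0\) with \(\mu(X\setminus K_0)<\eps/2\). Functions in \(\Bor(G|_{X_0})\) have the same reduced norm on \(G|_{X_0}\) and on \(G\). So if \((K,b)\) solves the problem on \(G|_{X_0}\) for \(1_{K_0}a1_{K_0}\) and \(\eps/2\), then \((K\cap K_0,b)\) solves the original problem. Hence we may assume that \(X\) is open in \(\R^d\) and that \(\mu\) is quasi-invariant. Each \(\gamma\in G\) now has a derivative \(D\gamma\defeq D\theta_B(s(\gamma))\in\GL_d\), where \(B\) is any slice containing \(\gamma\). This defines a homomorphism \(G\to\GL_d\).

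Write \(a=\sum_{j=1}^Na_j\), where \(a_j\in\Bor(G)\) vanishes outside a compact subset of a slice \(B_j\). Put \(U_j\defeq s(B_j)\) and \(\theta_j\defeq\theta_{B_j}\). Then \(a_j=f_j\circ s\) on \(B_j\) for a Borel function \(f_j\) with compact support in \(U_j\). Let
\[
M\defeq\max_j\norm{f_j}_\infty,\qquad\delta\defeq\frac\eps{N(3M+1)}.
\]
The classical theorem of Lusin gives \(e_j\in\Contc(U_j)\) such that the set \(X_1\subseteq X\) where \(e_j=f_j\) for all \(j\) satisfies \(\mu(X\setminus X_1)<\eps/2\). Define \(b_j\in\Contc(B_j)\subseteq\Contc(G)\) by \(b_j\defeq e_j\circ s\) on \(B_j\), and put \(b'\defeq\sum_jb_j\). Then \(b'=a\) on \(s^{-1}(X_1)\). We are going to find an open set \(V\subseteq X\) with
\begin{equation}
\label{eq:goal}
\mu(X_1\setminus V)<\eps/2,\qquad\norm{1_Vb'1_V}_\red\le\norm a_\red+\eps.
\end{equation}
This will finish the proof. Indeed, we then choose a compact set \(K\subseteq X_1\cap V\) with \(\mu(X\setminus K)<\eps\) and \(h\in\Contc(V)\) with \(1_K\le h\le1\), and we put \(b\defeq hb'h\).

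Let \(L_j\subseteq U_j\) be a compact neighbourhood of \(\supp e_j\cup\supp f_j\). Let \(H\subseteq\GL_d\) be a compact set containing \(1\) and all \(D\theta_j(y)\) for \(y\in L_j\). Choose \(Q\) and \((m_A)\) for \(H\) and \(\delta\) as in Lemma~\ref{lem:frames}. Let \(R\) bound \(\norm{u^{\pm1}}\) for \(u\in HQ\), and let \(T\) be the constant in Proposition~\ref{pro:bridges}. We drop the superscript \(\rho\) from now on. For all sufficiently small \(\rho\), the following hold for each \(j\):
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{i} the closed \(2T\rho\)-neighbourhood of \(\supp f_j\) lies in \(L_j\), and the closed \(T\rho\)-neighbourhood of \(L_j\) lies in \(U_j\);
\item\label{ii} \(\norm{(\theta_j)_*W_{y,z,u}-W_{\theta_j(y),\theta_j(z),D\theta_j(y)u}}<\delta\) for \(y\in L_j\), \(u\in Q\), \(\abs{z-y}\le R\rho\).
\end{enumerate}
Let \(V\) be the set of all \(y\in X\) with the following two properties:
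\begin{enumerate}[label=\textup{(\roman*)},start=3]
\item\label{iii} \(\overline{B(y,T\rho)}\subseteq X\), and \(\mu_{y,u}\) is defined for all \(u\in HQ\);
\item\label{iv} if \(y\in L_j\) and \(u\in Q\), then \(\mu_{\theta_j(y),D\theta_j(y)u}\) is defined and
\[
\int\abs{f_j(z)-e_j(y)}\dd\mu_{y,u}(z)<\delta,\qquad
\norm{(\theta_j)_*\mu_{y,u}-\mu_{\theta_j(y),D\theta_j(y)u}}<\delta.
\]
\end{enumerate}
The set \(V\) is open because \(e_j\) and \((y,u)\mapsto\mu_{y,u}\) are continuous and the sets \(Q\), \(HQ\) and \(L_j\) are compact. Lemma~\ref{lem:endpoints} shows that \(\mu(X_1\setminus V)\to0\) as \(\rho\to0\). We fix \(\rho\) so small that \ref{i}, \ref{ii} and the first half of~\eqref{eq:goal} hold.

It remains to bound the norm of the matrix \((b'(\gamma_k\gamma_i^{-1}))_{k,i}\) for any \(x\in X\) and any distinct \(\gamma_1,\dots,\gamma_n\in G_x\cap r^{-1}(V)\). For \(y\in V\) and \(u\in HQ\), define
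\[
\Pi_{y,u}\defeq\int W_{y,z,u}\dd\mu_{y,u}(z),\qquad\text{and put}\qquad
\Pi_i\defeq\int\Pi_{r(\gamma_i),u}\dd m_{D\gamma_i}(u).
\]
By~\ref{iii}, \(\Pi_i\) is a probability measure on \(\Omega_i\). Its paths stay within distance \(T\rho\) of \(r(\gamma_i)\). Define \(\Phi\) by~\eqref{eq:Phi} for these measures. We claim that
\begin{equation}
\label{eq:entries}
\bigl\lvert\Phi(a_j)_{ki}-b_j(\gamma_k\gamma_i^{-1})\bigr\rvert\le(3M+1)\delta\cdot1_{B_j}(\gamma_k\gamma_i^{-1})
\end{equation}
for all \(i,j,k\). Write \(g\defeq\gamma_k\gamma_i^{-1}\) and \(y\defeq s(g)=r(\gamma_i)\).

First assume \(g\in B_j\) and \(y\in L_j\). By~\ref{i}, \(\Pi_i\)-almost every path \(c\) lies in \(U_j\). Its lift in \(B_j\) starts at \(g\). Therefore,
\[
\iota_i(c)=\iota_k(\theta_j\circ c),\qquad a_j\bigl(g_{ki}(\iota_i(c))\bigr)=f_j(c(1)).
\]
Let \(A\defeq D\theta_j(y)\in H\). Then \ref{ii} and~\ref{iv} give \(\norm{(\theta_j)_*\Pi_{y,u}-\Pi_{\theta_j(y),Au}}\le2\delta\) for \(u\in Q\). We have \(r(\gamma_k)=\theta_j(y)\) and \(D\gamma_k=A\cdot D\gamma_i\), so that \(\norm{A_*m_{D\gamma_i}-m_{D\gamma_k}}<\delta\). Integrating over \(u\), we get
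\[
\int\abs{p_i-p_k}\dd P=\norm{(\theta_j)_*\Pi_i-\Pi_k}\le3\delta.
\]
Since \(\abs{\sqrt{p_kp_i}-p_i}\le\abs{p_k-p_i}\), the number \(\Phi(a_j)_{ki}\) differs by at most \(3M\delta\) from
\[
\int f_j(c(1))\dd\Pi_i(c)=\iint f_j(z)\dd\mu_{y,u}(z)\dd m_{D\gamma_i}(u).
\]
By~\ref{iv}, this differs from \(e_j(y)=b_j(g)\) by at most \(\delta\).

Now assume \(g\notin B_j\) or \(y\notin L_j\). Then \(b_j(g)=0\). Suppose that a path \(c\) within distance \(T\rho\) of \(y\) has a lift from \(g\) to an arrow where \(a_j\neq0\). Then \(c(1)\in\supp f_j\). So \(c\) lies in \(L_j\) by~\ref{i}, and it has a lift in \(B_j\). The two lifts agree at time \(1\), so they are equal by Lemma~\ref{lem:lifts}. This gives \(g\in B_j\) and \(y\in L_j\), a contradiction. Hence \(\Phi(a_j)_{ki}=0\) as well, and~\eqref{eq:entries} is proved.

Since \(B_j\) is a bisection, the right hand side of~\eqref{eq:entries} has at most one non-zero entry in each row and each column. So the matrices \(\Phi(a_j)\) and \((b_j(\gamma_k\gamma_i^{-1}))\) differ by at most \((3M+1)\delta\) in norm. Summing over \(j\) and using Proposition~\ref{pro:transport}, we get
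\[
\bigl\lVert\bigl(b'(\gamma_k\gamma_i^{-1})\bigr)_{k,i}\bigr\rVert\le\norm{\Phi(a)}+N(3M+1)\delta\le\norm a_\red+\eps.
\]
This is the second half of~\eqref{eq:goal}.
\end{proof}

\section{Inner exactness and ideals}
\label{sec:inner_exact}

The results of this section and the next only use the Lusin property. By Theorem~\ref{the:Lusin}, they apply to all sufficiently smooth groupoids and to their restrictions to locally closed, invariant subsets.

\begin{theorem}
\label{the:inner_exact}
If \(G\) has the Lusin property, then it is inner exact. In particular, if a countable group \(\Gamma\) acts on a manifold \(X\) by \(C^1\)-diffeomorphisms and \(U\subseteq X\) is open and invariant, then the following sequence is exact:
\[
\Cont_0(U)\rtimes_\red\Gamma\into\Cont_0(X)\rtimes_\red\Gamma\onto\Cont_0(X\setminus U)\rtimes_\red\Gamma.
\]
\end{theorem}

\begin{proof}
Only exactness in the middle of~\eqref{eq:sequence} is in question. Let \(\pi\) be a nondegenerate representation of \(\Cred(G)\) with kernel \(\Cred(G|_U)\). It vanishes on \(\Cont_0(U)\), so \(\bar\pi(1_Z)=1\). For \(a\in\Contc(G)\), Proposition~\ref{pro:tempered} bounds \(\norm{\pi(a)}\) by \(\sup_{x\in Z}\norm{\lambda_x(a)}\), which is the norm of the image of \(a\) in \(\Cred(G|_Z)\). Hence \(\pi\) factors through \(\Cred(G|_Z)\).
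\end{proof}

\begin{corollary}
\label{cor:iterated}
Let \(G\) have the Lusin property, and let an inverse semigroup \(S\) act on \(G\) by partial equivalences. Then \(\Cred(G)\rtimes_\red S\cong\Cred(G\rtimes S)\).
\end{corollary}

\begin{proof}
This holds for any inner exact groupoid by~\cite[Section~8.2]{BEM}.
\end{proof}

Here the action of \(S\) need not be smooth, and \(G\rtimes S\) need not be Hausdorff. The next consequence of inner exactness is standard, compare~\cite{BL}.

\begin{corollary}
\label{cor:ideals}
Let \(G\) have the Lusin property. Assume that the units with trivial isotropy are dense in each closed invariant subset of \(X\). Then \(U\mapsto\Cred(G|_U)\) is an isomorphism from the lattice of open invariant subsets onto the lattice of ideals in \(\Cred(G)\).
\end{corollary}

\begin{proof}
We have \(\Cred(G|_U)\cap\Cont_0(X)=\Cont_0(U)\). Conversely, let \(I\) be an ideal. Then \(I\cap\Cont_0(X)=\Cont_0(U)\) for an open invariant set \(U\), and \(I\supseteq\Cred(G|_U)\). By Theorem~\ref{the:inner_exact}, \(I/\Cred(G|_U)\) is an ideal in \(\Cred(G|_Z)\), and it meets \(\Cont_0(Z)\) trivially. If the units with trivial isotropy are dense in \(Z\), then any such ideal is zero by~\cite[Theorem~4.4]{Exel}.
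\end{proof}

\begin{remark}
Let \(\mu\) in Definition~\ref{def:Lusin} be the point mass at \(x\). The Lusin property then implies that each finitely supported function on the isotropy group at \(x\) extends to an element of \(\Contc(G)\) of almost the same reduced norm. So the norm that Christensen and Neshveyev~\cite{CN} put on the group algebra of the isotropy group is the reduced one. Boldrini~\cite{Boldrini} constructs a minimal Hausdorff étale groupoid where this fails. Minimal groupoids are inner exact, so the Lusin property is strictly stronger than inner exactness.
\end{remark}

\section{Weak containment and amenability}
\label{sec:amenability}

Let \(\mu\) be a quasi-invariant Radon measure on \(X\). Integrating the counting measures on the fibres \(G_x\) against \(\mu\) gives a measure \(\tilde\mu\) on \(G\). Let \(\lambda_\mu\defeq\int^\oplus\lambda_x\dd\mu(x)\) be the regular representation on \(L^2(G,\tilde\mu)\). Let \(\kappa_\mu\) be the \emph{Koopman representation} on \(L^2(X,\mu)\), that is, the integrated form of the trivial representation of \(G\). If \(a\in\Bor(G)\) is supported in an open bisection \(B\) and equals \(f\circ s\) there, then
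\[
\kappa_\mu(a)\xi=\Bigl(\frac{\mathrm d(\theta_B)_*\mu}{\mathrm d\mu}\Bigr)^{1/2}\cdot(f\xi)\circ\theta_B^{-1}.
\]

The measured groupoid \((G,\mu)\) is \emph{amenable} if it has an invariant mean. This is a unital, positive map \(L^\infty(G,\tilde\mu)\to L^\infty(X,\mu)\) that commutes with left translation by bisections and is \(L^\infty(X,\mu)\)-linear for the module structure given by \(r\). We use the following results of Anantharaman-Delaroche and Renault~\cite{ADR}. If \((G,\mu)\) is amenable, then \(\kappa_\mu\) is weakly contained in \(\lambda_\mu\) (Theorem~6.1.4). The groupoid \(G\) is topologically amenable if and only if \((G,\mu)\) is amenable for all quasi-invariant probability measures \(\mu\) (Theorem~3.3.7), if and only if \(\Cred(G)\) is nuclear (Corollary~6.2.14). In that case, \(\Cst(G)=\Cred(G)\) (Proposition~6.1.8).

\begin{proposition}
\label{pro:Koopman}
Let \(G\) have the Lusin property. Then \((G,\mu)\) is amenable if and only if the representation \(\kappa_\mu\) of \(\Cst(G)\) factors through \(\Cred(G)\).
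\end{proposition}

\begin{proof}
One direction was just recalled. Assume that \(\kappa_\mu\) factors through \(\Cred(G)\), and let \(a\in\Bor(G)\). The set of \(x\in X\) with \(\norm{\lambda_x(a)}\le\norm{\lambda_\mu(a)}\) is an invariant Borel set of full measure. So Proposition~\ref{pro:tempered} gives
\[
\norm{\kappa_\mu(a)}\le\norm{\lambda_\mu(a)}\qquad\text{for all }a\in\Bor(G).
\]
Now we can apply the usual argument with Arveson's Extension Theorem, as in~\cite{Matsumura}. It gives a completely positive contraction \(\Psi\colon\Bound(L^2(G,\tilde\mu))\to\Bound(L^2(X,\mu))\) with \(\Psi\circ\lambda_\mu=\kappa_\mu\) on \(\Bor(G)\). Its multiplicative domain contains \(\lambda_\mu(\Bor(G))\). If \(f\) is a bounded Borel function on \(X\) with compact support, then \(\lambda_\mu(f)\) multiplies by \(f\circ r\) and \(\kappa_\mu(f)\) multiplies by \(f\). Thus
\[
f\Psi(F)=\Psi\bigl((f\circ r)F\bigr)=\Psi(F)f\qquad\text{for }F\in L^\infty(G,\tilde\mu).
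\]
So \(\Psi\) restricts to a unital, positive, \(L^\infty(X,\mu)\)-linear map from \(L^\infty(G,\tilde\mu)\) to \(L^\infty(X,\mu)'=L^\infty(X,\mu)\). Translation by a relatively compact Borel bisection \(B\) is conjugation by \(\lambda_\mu(1_B)\) on one side and by \(\kappa_\mu(1_B)\) on the other. Hence this map is an invariant mean.
\end{proof}

Recall that \(A\subseteq\Bound(\mathcal H)\) has Lance's \emph{weak expectation property} if each nondegenerate representation \(\pi\) of \(A\) extends to a unital, completely positive map \(\Bound(\mathcal H)\to\pi(A)''\). This does not depend on the faithful representation on \(\mathcal H\), and nuclear \(\Cst\)-algebras have this property.

\begin{theorem}
\label{the:amenable}
Let \(G\) have the Lusin property. The following are equivalent:
\begin{enumerate}
\item \(G\) is topologically amenable;
\item the quotient map \(\Cst(G)\to\Cred(G)\) is injective;
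\item \(\Cred(G)\) has the weak expectation property.
\end{enumerate}
In particular, a \(C^1\)-action of a countable group \(\Gamma\) on a manifold \(X\) is amenable if and only if \(\Cont_0(X)\rtimes\Gamma=\Cont_0(X)\rtimes_\red\Gamma\).
\end{theorem}

\begin{proof}
By the results recalled above, (1) implies (2) and~(3). Proposition~\ref{pro:Koopman} shows that (2) implies~(1). Assume~(3), and let \(\mu\) be a quasi-invariant probability measure. The vector \(1\in L^2(X,\mu)\) is cyclic for \(\kappa_\mu\). By Proposition~\ref{pro:Koopman}, it is therefore enough to prove
\begin{equation}
\label{eq:state}
\abs{\braket1{\kappa_\mu(a)1}}\le\norm a_\red\qquad\text{for }a\in\Contc(G).
\end{equation}
Represent \(\Cred(G)\) on \(\ell^2(G)=\bigoplus_x\ell^2(G_x)\), and extend \(\lambda_\mu\) to a unital, completely positive map \(\Bound(\ell^2(G))\to\lambda_\mu(\Cred(G))''\). Compose it with the canonical conditional expectation onto \(L^\infty(X,\mu)\), and restrict to \(\ell^\infty(G)\). The resulting unital, positive map \(\mathfrak m\) satisfies \(\mathfrak m(bFb^*)=\kappa_\mu(b)\mathfrak m(F)\kappa_\mu(b)^*\) whenever \(b\in\Contc(G)\) is supported in an open bisection. So the state \(\omega(F)\defeq\int\mathfrak m(F)\dd\mu\) on \(\ell^\infty(G)\) satisfies
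\begin{equation}
\label{eq:omega}
\omega(bFb^*)=\int\mathfrak m(F)\abs{\kappa_\mu(b^*)1}^2\dd\mu.
\end{equation}

Write \(a\) as a linear combination of finitely many such functions \(b_j\), all with non-negative values. Put \(\eta_j\defeq\kappa_\mu(b_j^*)1\ge0\). Given \(\eps>0\), choose \(0\le h_j\in\Contc(X)\) with \(\norm{\eta_j^2-h_j^2}_1<\eps^2\). By~\eqref{eq:omega}, the functionals \(F\mapsto\omega(b_jFb_j^*-h_jFh_j)\) have norm less than \(\eps^2\). The maps \(F\mapsto b_jFb_j^*-h_jFh_j\) are normal. Hence \(\omega\) is a weak\(^*\) limit of normal states that satisfy the same finitely many inequalities. (Otherwise, the normal states in some convex neighbourhood of \(\omega\) would give a convex set of tuples of functionals that misses the open \(\eps^2\)-ball. A functional that separates it from this ball would also separate the tuple given by \(\omega\).) Each of these normal states comes from a unit vector \(\xi\ge0\) in \(\ell^2(G)\). Since \((p-q)^2\le\abs{p^2-q^2}\) for \(p,q\ge0\), we have
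\[
\norm{b_j^*\xi-h_j\xi}_2<\eps,\qquad\norm{\eta_j-h_j}_2<\eps.
\]
We may choose \(\xi\) so that \(\braket\xi{h_j\xi}\) is within \(\eps\) of \(\omega(h_j)=\int h_j\dd\mu\) for all \(j\). Then \(\braket\xi{b_j\xi}\) is within \(3\eps\) of \(\int\eta_j\dd\mu=\braket1{\kappa_\mu(b_j)1}\). Since \(\abs{\braket\xi{a\xi}}\le\norm a_\red\) and \(\eps\) is arbitrary, this proves~\eqref{eq:state}.
\end{proof}

Proposition~\ref{pro:Koopman} also has a purely dynamical consequence.

\begin{corollary}
\label{cor:limits}
Let \(G\) have the Lusin property. Let \(\mu_n\) be invariant Radon measures on \(X\) that converge vaguely to a Radon measure \(\mu\). If all \((G,\mu_n)\) are amenable, then so is \((G,\mu)\).
\end{corollary}

\begin{proof}
The measure \(\mu\) is invariant. For \(a\in\Contc(G)\) and \(\xi\in\Contc(X)\), the function \(\eta\defeq\kappa_\nu(a)\xi\) belongs to \(\Contc(X)\) and is the same for all invariant measures \(\nu\). The inequalities \(\int\abs\eta^2\dd\mu_n\le\norm a_\red^2\int\abs\xi^2\dd\mu_n\) pass to the limit. So \(\kappa_\mu\) factors through \(\Cred(G)\).
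\end{proof}

In particular, finite orbits with amenable isotropy groups can only equidistribute towards amenable measures. The counterexamples built from group bundles in~\cite{HLS,Willett} rely on the opposite behaviour. So these bundles cannot occur as restrictions of sufficiently smooth groupoids to closed invariant subsets.

\section{Foliations}
\label{sec:foliations}

Let \(\mathcal F\) be a foliation of class \(C^2\) on a second countable manifold \(M\) without boundary, not necessarily compact. Let \(\Hol(\mathcal F)\) be its holonomy groupoid, and let \(\Cst(M,\mathcal F)\) and \(\Cred(M,\mathcal F)\) be the full and reduced \(\Cst\)-algebras of this groupoid. It is Hausdorff, for instance, if \(\mathcal F\) is transversely real analytic or has no holonomy.

\begin{theorem}
\label{the:foliations}
Assume that \(\Hol(\mathcal F)\) is Hausdorff.
\begin{enumerate}
\item The groupoid \(\Hol(\mathcal F)\) is inner exact. It satisfies~\eqref{eq:iterated} for all actions of inverse semigroups by partial equivalences.
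\item It is amenable if and only if \(\Cst(M,\mathcal F)=\Cred(M,\mathcal F)\), if and only if \(\Cred(M,\mathcal F)\) has the weak expectation property.
\item If \(\mathcal F\) has no holonomy, then the ideals in \(\Cred(M,\mathcal F)\) correspond bijectively to the open saturated subsets of \(M\).
\end{enumerate}
\end{theorem}

\begin{proof}
Let \(X\) be a complete transversal. Then \(G\defeq\Hol(\mathcal F)|_X\) is a second countable, Hausdorff, étale groupoid of class \(C^2\). So it has the Lusin property. The arrows with source in \(X\) form an equivalence between \(\Hol(\mathcal F)\) and \(G\). It gives imprimitivity bimodules between the full and between the reduced \(\Cst\)-algebras, and the Rieffel correspondence matches the kernels of the two regular representations~\cite{SW}. Amenability is invariant under equivalence by~\cite[Theorem~2.2.17]{ADR}, and the weak expectation property is Morita invariant. So (2) follows from Theorem~\ref{the:amenable}.

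Let \(U\subseteq M\) be open and saturated, with complement \(Z\). The equivalence restricts to equivalences over \(U\) and over \(Z\). The reduced imprimitivity bimodule over \(U\) is a subbimodule of the one over \(M\), and the one over \(Z\) is a quotient of it. Hence the Rieffel correspondence matches the ideals defined by \(U\) and \(U\cap X\), and it matches the kernels of the restriction maps to \(Z\) and \(Z\cap X\). So (1) and~(3) follow from Theorem~\ref{the:inner_exact}, \cite[Section~8.2]{BEM} and Corollary~\ref{cor:ideals}.
\end{proof}

\subsection{A counterexample}

Our proof uses the Hausdorff property to lift paths uniquely. It cannot be dropped from Theorem~\ref{the:foliations}(1), by the foliations in~\cite{HLS}. The following variant of Willett's example~\cite{Willett} shows that both Theorem~\ref{the:inner_exact} and Theorem~\ref{the:amenable} fail for smooth étale groupoids that are not Hausdorff.

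\begin{example}
\label{exa:non-Hausdorff}
Let \(\Gamma\) be the free group on two generators, and let \(\Gamma_n\) be the intersection of its normal subgroups of index at most \(n\). For \(f\in\C[\Gamma]\), the norms of \(f\) in \(\Cst(\Gamma/\Gamma_n)\) converge to its norm in \(\Cst(\Gamma)\), by a theorem of Lubotzky and Shalom~\cite{LS}. Let \(Z\subseteq\R\) be the middle-third Cantor set. Let \(G\) be the quotient of the group bundle \(\R\times\Gamma\) with fibre \(\Gamma\) over \(Z\), fibre \(\Gamma/\Gamma_n\) over the gaps of length \(3^{-n}\), and trivial fibre outside \([0,1]\). This is a non-Hausdorff étale groupoid. It is smooth because each \(\theta_B\) is an identity map, and it is not amenable.

The image of \(\Contc(\R)\otimes\C[\Gamma]\) is dense in \(\Cst(G)\), and \(\Cont_0(\R)\) is central. So the full norm of an element \(a\) of this image is the supremum of the norms of \(a(x)\) in the full \(\Cst\)-algebras of the fibres. For \(x\notin Z\), the fibre is finite, and this norm is \(\norm{\lambda_x(a)}\). Each \(x\in Z\) is a limit of points \(x_n\) in gaps of length \(3^{-n}\), and then
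\[
\norm{a(x)}_{\Cst(\Gamma)}=\lim_n\norm{a(x)}_{\Cst(\Gamma/\Gamma_n)}=\lim_n\norm{\lambda_{x_n}(a)}\le\norm a_\red.
\]
Thus \(\Cst(G)=\Cred(G)\). Its quotient by \(\Cred(G|_{\R\setminus Z})\) is \(\Cont(Z)\otimes\Cst(\Gamma)\), whereas \(\Cred(G|_Z)=\Cont(Z)\otimes\Cred(\Gamma)\). So \(G\) is not inner exact.
\end{example}

The exponent \(1/2\) in Definition~\ref{def:smooth} only enters through the convergence of the series in the proof of Proposition~\ref{pro:bridges}. We do not know whether all Hausdorff étale groupoids of class \(C^1\) have the Lusin property.

\begin{thebibliography}{99}

\bibitem{AD} C. Anantharaman-Delaroche, \emph{Amenability, exactness and weak containment property for groupoids}, arXiv:2306.17613.

\bibitem{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monographies de L'Enseignement Mathématique, vol.~36, Geneva, 2000.

\bibitem{Boldrini} P. Boldrini, \emph{A characterization of simplicity of reduced groupoid C*-algebras}, arXiv:2609.21553.

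\bibitem{BL} C. Bönicke and K. Li, \emph{Ideal structure and pure infiniteness of ample groupoid C*-algebras}, Ergodic Theory Dynam. Systems \textbf{40} (2020), 34--63.

\bibitem{BEW:minimal} A. Buss, S. Echterhoff and R. Willett, \emph{The minimal exact crossed product}, Doc. Math. \textbf{23} (2018), 2043--2077; with an erratum in arXiv:1804.02725.

\bibitem{BEW:amenability} A. Buss, S. Echterhoff and R. Willett, \emph{Amenability and weak containment for actions of locally compact groups on C*-algebras}, arXiv:2003.03469.

\bibitem{BEM} A. Buss, R. Exel and R. Meyer, \emph{Reduced C*-algebras of Fell bundles over inverse semigroups}, Israel J. Math. \textbf{220} (2017), 225--274.

\bibitem{CN} J. Christensen and S. Neshveyev, \emph{(Non)exotic completions of the group algebras of isotropy groups}, Int. Math. Res. Not. IMRN (2022).

\bibitem{Exel} R. Exel, \emph{Non-Hausdorff étale groupoids}, Proc. Amer. Math. Soc. \textbf{139} (2011), 897--907.

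\bibitem{FS} T. Fack and G. Skandalis, \emph{Sur les représentations et idéaux de la C*-algèbre d'un feuilletage}, J. Operator Theory \textbf{8} (1982), 95--129.

\bibitem{FLZ} B. Fu, K. Li and J. Zhang, \emph{Quasi-locality and weak containment for Roe algebras}, arXiv:2611.21255.

\bibitem{HLS} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002), 330--354.

\bibitem{Kakutani} S. Kakutani, \emph{On equivalence of infinite product measures}, Ann. of Math. (2) \textbf{49} (1948), 214--224.

\bibitem{Kranz} J. Kranz, \emph{The weak containment problem for étale groupoids which are strongly amenable at infinity}, J. Operator Theory \textbf{89} (2023).

\bibitem{LS} A. Lubotzky and Y. Shalom, \emph{Finite representations in the unitary dual and Ramanujan groups}, Discrete geometric analysis, Contemp. Math., vol.~347, Amer. Math. Soc., 2004, pp.~173--189.

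\bibitem{Matsumura} M. Matsumura, \emph{A characterization of amenability of group actions on C*-algebras}, J. Operator Theory \textbf{72} (2014), 41--47.

\bibitem{Renault} J. Renault, \emph{The ideal structure of groupoid crossed product C*-algebras}, with an appendix by G. Skandalis, J. Operator Theory \textbf{25} (1991), 3--36.

\bibitem{Shavgulidze} E. T. Shavgulidze, \emph{An example of a measure quasi-invariant under the action of the diffeomorphism group of the circle}, Funct. Anal. Appl. \textbf{12} (1978), 203--207.

\bibitem{SW} A. Sims and D. P. Williams, \emph{Renault's equivalence theorem for reduced groupoid C*-algebras}, J. Operator Theory \textbf{68} (2012), 223--239.

\bibitem{Willett} R. Willett, \emph{A non-amenable groupoid whose maximal and reduced C*-algebras are the same}, Münster J. Math. \textbf{8} (2015), 241--252.

\end{thebibliography}
\end{document}
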